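\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\I}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\title{Optimal Long Mollifiers for the Zeta-Function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We ask how small the mean square of $1-\zeta(s)M(s)$ on the segment
$s=1/2+it$, $T\le t\le2T$, can be when $M$ is a Dirichlet polynomial of
length $T^\theta$ with first coefficient $1$. On the Riemann hypothesis, a
smoothly weighted M\"obius sum makes it $O(1/\theta)$ for all $\theta\ge1$.
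This matches a lower bound of Radziwi\l\l. If Montgomery's pair correlation
conjecture also holds, the least value is
$1/(\theta+1/2)+O(\theta^{-3+\eps})$, and Levinson's mollifier is not
optimal for large $\theta$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

Let $T$ be large and let $N=T^\theta$. A mollifier of length $N$ is a
Dirichlet polynomial $M(s)=\sum_{n\le N}a_nn^{-s}$ with $a_1=1$. Its quality
is measured by
\[
 \I(M)=\frac1T\int_T^{2T}
 \bigl|1-\zeta(\tfrac12+it)M(\tfrac12+it)\bigr|^2\,dt.
\]
The classical choice is Levinson's mollifier
\[
 V_N(s)=\sum_{n\le N}\frac{\mu(n)}{n^s}\Bigl(1-\frac{\log n}{\log N}\Bigr).
\]
The work of Levinson \cite{L74} gives $\I(V_N)\to1/\theta$ for $\theta<1/2$,
and Conrey \cite{C89} reached $\theta<4/7$. Farmer's $\theta=\infty$
conjecture \cite{F93} predicts the same limit for every $\theta$. Conrey and
Snaith \cite{CS07} derived it from the ratios conjecture. Bettin and Gonek
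\cite{BG17} showed that an upper bound of this type over $[0,T]$ already
implies the Riemann hypothesis (RH).

The problem of minimizing $\I(M)$ for arbitrary $\theta$ was taken up by
Radziwi\l\l{} \cite{R12}. For coefficients $a_n\ll n^\eps$, he proved that
\begin{equation}\label{eq:radziwill}
 \I(M)\ge c/\theta\qquad(T\ge T_0(\theta))
\end{equation}
with an absolute constant $c>0$. His paper also contains Soundararajan's
proof that $V_N$ is asymptotically optimal for $\theta<1/2$, and the
expectation that it remains so for all $\theta$. On RH and the pair
correlation conjecture, however, his lower bound has the main term
$1/(\theta+1/2)$ in place of $1/\theta$.

Two questions are thus left open. The first is whether RH yields mollifiers
of the quality allowed by \eqref{eq:radziwill}. We know of no earlier upper
bound that tends to zero as $\theta\to\infty$, either on RH or on RH together
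with pair correlation. The second is whether Levinson's mollifier is optimal.
This paper answers the first question affirmatively and, under the same two
conjectures as in \cite{R12}, the second negatively.

Let $k$ be a smooth probability density on $\R$ supported in $[0,1]$, and put
\[
 w(u)=\int_u^\infty k(r)\,dr,\qquad
 \widehat k(z)=\int_0^1k(u)e^{uz}\,du.
\]
We call $w$ \emph{admissible} if, for every $0<\nu<1$,
\begin{equation}\label{eq:decay}
 |\widehat k(z)|\ll_\nu\exp\bigl(\max(\re z,0)-|z|^\nu\bigr),\qquad z\in\C.
\end{equation}
An example is given in Section~\ref{subsec:prelim}. The first theorem
requires RH only.

\begin{theorem}\label{thm:order}
Assume RH. Let $w$ be admissible and put
\[
 M_N(s)=\sum_{n\le N}\frac{\mu(n)}{n^s}\,w\Bigl(\frac{\log n}{\log N}\Bigr).
\]
Then, for every $q\ge1$ and uniformly for $N\ge T\ge T_0$,
\[
 \frac1T\int_T^{2T}\bigl|1-\zeta(\tfrac12+it)M_N(\tfrac12+it)\bigr|^q\,dt
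 \ll_{q,w}\frac{\log T}{\log N}.
\]
\end{theorem}

Let $\I_*(\theta,T)$ be the minimum of $\I(M)$ over the mollifiers of length
$T^\theta$ with $|a_n|\le1$. By Theorem~\ref{thm:order} and
\eqref{eq:radziwill}, RH implies that $\I_*(\theta,T)\asymp1/\theta$ for
$\theta\ge1$ and $T\ge T_0(\theta)$. Nothing is assumed about the
multiplicities or spacings of the zeros, or about $\zeta'(\rho)$.

For the finer behavior of $\I_*$ we use Montgomery's conjecture \cite{M73}.
Write $\rho=1/2+i\gamma$ for the nontrivial zeros, repeated according to
multiplicity. The conjecture states that, for every $\lambda>0$,
\begin{equation}\label{eq:pc}
 \lim_{T\to\infty}\frac{2\pi}{T\log T}
 \sum_{\substack{0<\gamma,\gamma'\le T\\
 |\gamma-\gamma'|\le2\pi\lambda/\log T}}1
 =1+\int_{-\lambda}^{\lambda}
 \Bigl(1-\frac{\sin^2\pi x}{(\pi x)^2}\Bigr)dx.
\end{equation}
The second theorem shows that the term $1/2$ in Radziwi\l\l's bound is
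genuine.

\begin{theorem}\label{thm:optimal}
Assume RH and \eqref{eq:pc}, and let $\eps>0$. For $\theta\ge40$, the lower
and upper limits of $\I_*(\theta,T)$ as $T\to\infty$ are both
\[
 \frac1{\theta+1/2}+O_\eps(\theta^{-3+\eps}).
\]
\end{theorem}

The new assertion is the upper bound. The lower bound follows the idea of
\cite{R12}; we include a proof, which applies to all coefficients of size
$T^{O(1)}$. The third theorem compares the minimum with Levinson's mollifier.

\begin{theorem}\label{thm:levinson}
Assume RH and \eqref{eq:pc}. For every sufficiently large $\theta$,
\[
 \liminf_{T\to\infty}\bigl(\I(V_{T^\theta})-\I_*(\theta,T)\bigr)
 \ge\frac1{5\theta^2}.
\]
\end{theorem}

Farmer's conjecture is neither assumed nor proved here.

One step of the construction follows the work of Ma, Lu and Zu
\cite{MLZ26} on Helson forms, where they pass between integrals and values at
$\log n$ by Euler summation. They also remove a singularity with the cutoff
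$1-e^{-u(s-1/2)}$, whose error is a translation on the Laplace side. A similar
cutoff appears here at the zeros. With $L=\log N$, the function $\zeta M_N$ behaves
near an isolated zero $\rho$ like
\[
 \int_0^1\bigl(1-e^{-uL(s-\rho)}\bigr)k(u)\,du.
\]
The same cutoffs can be used to correct a Dirichlet polynomial $H$ so that it
becomes divisible by $\zeta$. For Theorem~\ref{thm:optimal} we take $H$ of
length almost $NT$. By the functional equation, division by $\zeta$ shortens
it by a factor $T$. The quotient is not a Dirichlet polynomial, but the
translation confines its continuous part to $x\ge\sqrt N$. There Euler
summation converts it into one.

Several other ideas are borrowed. Quotients $\zeta(s)/\zeta(s+\eps)$ were used
for the Nyman--Beurling criterion in \cite{BD03,BR10}, and the expansion of a
mollifier over the zeros appears in \cite{BCF13}. The choice of a contour
according to the local number of zeros follows Soundararajan \cite{S09}. Tail
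bounds of the kind in Lemma~\ref{lem:tail} occur in \cite{S09,Ro17}.

Section~\ref{sec:smooth} develops the cutoff construction and proves
Theorem~\ref{thm:order}. Section~\ref{sec:optimal} constructs the nearly
optimal mollifier and proves the other two theorems.

\section{Mollifiers with a smooth cutoff}\label{sec:smooth}

\subsection{Preliminaries}\label{subsec:prelim}
We assume RH throughout, take $T$ large and $\theta\ge1$, and write
\[
 \cL=\log T,\qquad L=\log N=\theta\cL,\qquad s=\tfrac12+it,
\]
\[
 J=[T/2,3T],\qquad J_0=[0.9T,2.1T].
\]

Admissible weights are supplied by Ingham's construction \cite{I34}. Let
$c_j=c/(j\log^2(j+1))$, with $c$ chosen so that $\sum_{j\ge1}c_j=1/2$. Let $k$
be the density of $1/2+\sum_jc_jX_j$, where the $X_j$ are independent and
uniform on $[0,1]$. Then $k$ is supported in $[1/2,1]$, and
\[
 |\widehat k(z)|\le e^{\max(\re z,0)}
 \prod_{j\ge1}\min\Bigl(1,\frac2{c_j|z|}\Bigr).
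\]
For large $|z|$, there are $\gg|z|/\log^2|z|$ factors smaller than $1/e$.
This gives \eqref{eq:decay}.

We use the following facts from \cite[Theorems~9.3, 9.6(B), 14.13, 14.21 and
Section~14.2]{T86}. The number of ordinates in $(0,\tau]$ is
\[
 \frac\tau{2\pi}\log\frac\tau{2\pi e}+\frac78+S(\tau)+O(1/\tau),
 \qquad S(\tau)\ll\frac{\log\tau}{\log\log\tau}.
\]
For $1/L\le|\re v-1/2|\le1/4$,
\begin{equation}\label{eq:crude}
 |\zeta(v)|^{-1}\le\exp\bigl(C\log(|\im v|+2)\log L\bigr).
\end{equation}
On every fixed closed vertical strip in $\re v>-2$ that misses the critical
line, $1/\zeta(v)\ll1+|\im v|$. Finally, Selberg's formula states that, for
$\tau>2$, $4\le X\le\tau^2$ and $\sigma_1=1/2+1/\log X$,
\begin{equation}\label{eq:selberg}
 \begin{aligned}
 S(\tau)={}&\frac1\pi\im\sum_{n<X^2}
 \frac{\Lambda_X(n)}{n^{\sigma_1+i\tau}\log n}\\
 &+O\Bigl(\frac1{\log X}\Bigl|\sum_{n<X^2}
 \frac{\Lambda_X(n)}{n^{\sigma_1+i\tau}}\Bigr|+\frac{\log\tau}{\log X}\Bigr),
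 \end{aligned}
\end{equation}
where $0\le\Lambda_X(n)\le\Lambda(n)$.

For $t\in J$, we measure the irregularity of the zeros near $t$ by
\[
 Y(t)=3+\sup_{\tau,\tau'\in[T/4,4T]}
 \Bigl(|S(\tau)-S(\tau')|-|\cL(\tau-t)|^{1/2}-|\cL(\tau'-t)|^{1/2}\Bigr).
\]
Then
\begin{equation}\label{eq:Y}
 3\le Y(t)\le\cL/4,\qquad |Y(t)-Y(t')|\le2|\cL(t-t')|^{1/2}.
\end{equation}
Put $u_\gamma=\cL(\gamma-t)$. For $|u|\le\cL^7$, the signed number of points
$u_\gamma$ between $0$ and $u$ equals
\begin{equation}\label{eq:count}
 \lambda_tu+O\bigl(Y(t)+|u|^{1/2}\bigr),\qquad
 \lambda_t=\frac{\log(t/2\pi)}{2\pi\cL}.
\end{equation}

\begin{lemma}\label{lem:tail}
There is an absolute constant $c_0>0$ such that
\[
 \int_JY(t)^{c_0Y(t)}\,dt\ll T.
\]
\end{lemma}
\begin{proof}
Suppose that $Y(t)>V$, where $V$ exceeds a large constant. On an interval of
length $1/\cL$ in $[T/4,4T]$, the function $S$ decreases by at most $1$. Since
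also $S=o(\cL)$ there, we can find integers $j,j'$ with
\begin{equation}\label{eq:event}
 S(t+j/\cL)-S(t+j'/\cL)>Z/2,\qquad Z=V+|j|^{1/2}+|j'|^{1/2}\le\cL.
\end{equation}
Fix $j,j'$ and apply \eqref{eq:selberg} at both points with
$\log X=B\cL/Z$. Choose the absolute constant $B\ge2$ so that the terms
$O(\log\tau/\log X)$ total at most $Z/4$. For $V\ge2B$ we have
$4\le X\le\sqrt T$.

The remaining terms are the difference of the two main sums and the two sums
in the error terms. Since $|j-j'|\le2Z^2$, the event \eqref{eq:event} forces
one of three fixed polynomials $\sum_{n<X^2}c(n)n^{-1/2-it}$, with
\[
 |c(n)|\le\frac{2\Lambda(n)}{\log n}\min\Bigl(1,\frac{Z^2\log n}{\cL}\Bigr),
\]
to have modulus $\gg Z$. By Mertens' estimates, the proper prime powers
contribute $O(\log Z)$, and $\sum_p|c(p)|^2/p\ll\log Z$. Take
$\ell=\lfloor Z/(2B)\rfloor$, so that $X^{2\ell}\le T$. The mean value theorem
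for Dirichlet polynomials gives
\[
 \int_J\Bigl|\sum_{p<X^2}\frac{c(p)}{p^{1/2+it}}\Bigr|^{2\ell}dt
 \ll T\,\ell!\,(C\log Z)^\ell.
\]
Thus \eqref{eq:event} holds on a set of measure
$\ll T(CZ^{-1}\log Z)^\ell\ll TZ^{-cZ}$. Summing over $j,j'$, we find that
$Y>V$ on a set of measure $\ll TV^{-cV}$. The lemma follows with $c_0=c/2$.
\end{proof}

\subsection{Quotients of translates}
We begin with a partial fraction expansion whose remainder is bounded.

\begin{lemma}\label{lem:partial}
If $t\in J$ and $|v-s|\le2\cL^2$, then
\[
 \frac{\zeta'}{\zeta}(v)
 =\sum_{|u_\gamma|\le\cL^7}\frac1{v-\rho}-\frac{\cL}2+O(1).
\]
\end{lemma}
\begin{proof}
Hadamard's product and Stirling's formula give this identity with the sum
extended symmetrically over all zeros. In the part with $|\gamma-t|>\cL^6$,
replacing $v$ by $s$ costs $O(\cL^{-3})$. Partial summation with the zero
counting formula then gives
\[
 \sum_{|\gamma-t|>\cL^6}\frac1{t-\gamma}
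 =\frac1{2\pi}\int_{\cL^6}^\infty\log\frac{|t-r|}{t+r}\,\frac{dr}r+O(1)=O(1).
 \qedhere
\]
\end{proof}

From now on $z=x+iy$ and $z_\rho=L(\rho-s)$, so that the $z_\rho$ are the
zeros of $\zeta(s+z/L)$ on the imaginary axis.

\begin{lemma}\label{lem:ratio}
Let $t\in J$, $|x|\le L/4$ and $|y|\le L\cL^2$. If
$|z-z_\rho|\ge\delta>0$ for all $\rho$, then
\[
 \log\Bigl|\frac{\zeta(s)}{\zeta(s+z/L)}\Bigr|
 \le C\bigl(|x|+|y|^{2/3}\bigr)
 +C\bigl(Y(t)+|y|^{1/2}\bigr)\log\Bigl(e+\frac{|y|}\delta\Bigr),
\]
where $C$ is absolute.
\end{lemma}
\begin{proof}
We may assume that $\zeta(s)\ne0$. Integrating the formula of
Lemma~\ref{lem:partial}, and using $|y|/L\le|y|^{2/3}$, we obtain
\[
 \log\Bigl|\frac{\zeta(s)}{\zeta(s+z/L)}\Bigr|
 =\sum_{|u_\gamma|\le\cL^7}\log\frac{|u_\gamma|}{|z/\theta-iu_\gamma|}
 +O\bigl(|x|+|y|^{2/3}\bigr).
\]
If $y=0$, every term of the sum is nonpositive. Otherwise we decrease
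$\delta$, if necessary, to $|y|$. Put $y_1=y/\theta$ and
$\delta_1=\delta/\theta$, so that $\delta_1\le|y_1|\le\cL^3$. Each term is at
most $f(u_\gamma)$, where
\[
 f(u)=\log\max(\delta_1,|u|)-\log\max(\delta_1,|u-y_1|).
\]
We sum $f(u_\gamma)$ by parts using \eqref{eq:count}. The main term is
\[
 \lambda_t\int_{-\cL^7}^{\cL^7}f(u)\,du\ll y_1^2\cL^{-7}\ll1.
\]
The boundary terms are $O(1)$, because $f(\pm\cL^7)\ll\cL^{-4}$. The variation
of $f$ on $|u|\le2|y_1|$ is $O(\log(e+|y|/\delta))$, and
$|f'(u)|\ll|y_1|/u^2$ outside this interval. Hence
\[
 \int_{\R}|f'(u)|\bigl(Y(t)+|u|^{1/2}\bigr)\,du
 \ll\bigl(Y(t)+|y_1|^{1/2}\bigr)\log\Bigl(e+\frac{|y|}\delta\Bigr).
\]
Since $|y_1|\le|y|$, this completes the proof.
\end{proof}

\subsection{Cutoffs at the zeros}
Let $H(v)=\sum_nh(n)n^{-v}$ be a Dirichlet polynomial and let $w$ be
admissible. For $0<c\le L$, define
\[
 A_\pm(s)=\pm\frac1{2\pi i}\int_{\re z=\pm c}
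 \frac{H(s+z/L)}{\zeta(s+z/L)}\,\widehat k(z)\,\frac{dz}z.
\]
These integrals do not depend on $c$. Taking $c=L$ and integrating termwise,
we find that
\begin{equation}\label{eq:Aplus}
 A_+(s)=\sum_{n\le N}\frac{(\mu*h)(n)}{n^s}\,w\Bigl(\frac{\log n}L\Bigr).
\end{equation}
We shall estimate the remainder
\[
 E_H(s)=H(s)-\zeta(s)\bigl(A_+(s)+A_-(s)\bigr).
\]
Let $\Delta_1\le\Delta_2$ be the two smallest of the numbers $L|t-\gamma|$,
counted with multiplicity, and let $\rho_1=1/2+i\gamma_1$ be a zero nearest to
$s$. Since $S(\tau)=o(\log\tau)$, we have $\Delta_2\le L$ for $t\in J$.

\begin{proposition}\label{prop:cutoff}
Let $t\in J_0$ with $\zeta(s)\ne0$, and put $Y=Y(t)$. Suppose that
\begin{equation}\label{eq:H}
 |H(s+z/L)|\le C_0Y\exp\bigl(2|x|+|y|^{1/2}\bigr),\qquad |x|\le Y.
\end{equation}
Then, for every $\eps>0$,
\[
 |E_H(s)|\ll_{\eps,w,C_0}Y^{\eps Y}
 \Bigl(\frac{|H(\rho_1)|}{(1+\Delta_1)^2}+\frac1{(1+\Delta_2)^2}\Bigr).
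\]
\end{proposition}
\begin{proof}
Put
\[
 F_H(z)=\frac{\zeta(s)}{\zeta(s+z/L)}\,H(s+z/L)\,\frac{\widehat k(z)}z.
\]
Its residue at zero is $H(s)$, and
\begin{equation}\label{eq:two-lines}
 E_H(s)=H(s)-\frac1{2\pi i}
 \Bigl(\int_{\re z=Y}-\int_{\re z=-Y}\Bigr)F_H(z)\,dz.
\end{equation}
Call $z$ \emph{regular} if $|x|=Y$, or if
\[
 |x|\le Y,\qquad 0<|y|\le L\cL^2,\qquad
 \min_\rho|z-z_\rho|\ge\tfrac14\min(Y,|y|).
\]
For regular $z$ and $3/4<\nu<1$,
\[
 \log|zF_H(z)|\le C\bigl(Y+|y|^{2/3}\bigr)
 +CY\log\Bigl(e+\frac{|y|}Y\Bigr)-|y|^\nu+O_\nu(1),
\]
with $C$ independent of $\nu$. This follows from \eqref{eq:decay} and
\eqref{eq:H}, together with Lemma~\ref{lem:ratio} when $|y|\le L\cL^2$, and
with \eqref{eq:crude} and $\zeta(s)\ll T$ when $|y|>L\cL^2$. Writing
$|y|/Y=Y^{1/\nu-1}(|y|^\nu/Y)^{1/\nu}$, we see that
\[
 CY\log\Bigl(e+\frac{|y|}Y\Bigr)
 \le C\Bigl(\frac1\nu-1\Bigr)Y\log Y+\frac12|y|^\nu+O(Y).
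\]
Choosing $\nu$ close to $1$, we conclude that
\begin{equation}\label{eq:regular}
 |zF_H(z)|\ll Y^{\eps Y-1}\exp(-|y|^{1/2})\qquad\text{for regular }z.
\end{equation}

If $\Delta_2\le8$, the assertion follows directly from \eqref{eq:two-lines}.
Suppose that $\Delta_2>8$. Put $D=\Delta_2/8$ if $\Delta_1>\Delta_2/4$, and
$D=\Delta_2/2$ otherwise. All boundary points of the rectangle $|x|\le Y$,
$|y|\le D$ are regular. We apply the residue theorem to this rectangle. The
residue at zero cancels the term $H(s)$ in \eqref{eq:two-lines}. By
\eqref{eq:regular}, the two horizontal sides and the four remaining half-lines
contribute $O(Y^{\eps Y}\Delta_2^{-2})$.

If $\Delta_1>\Delta_2/4$, there is no other pole in the rectangle. Otherwise
$\rho_1$ is simple, and there is one more residue, at $z_{\rho_1}$. It equals
$H(\rho_1)$ times the residue of $F_1$, the function corresponding to $H=1$.
We compute the latter on the circle about $z_{\rho_1}$ of radius
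$\frac12\min(Y,\Delta_1)$. The points of this circle are regular and satisfy
$|y|\ge\Delta_1/2$. Hence \eqref{eq:regular} bounds the residue of $F_1$ by
$O(Y^{\eps Y}(1+\Delta_1)^{-2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Take $H=1$. Then $A_+=M_N$ by \eqref{eq:Aplus}. On the line $\re z=-L$, the
functional equation gives
\[
 \frac1{|\zeta(s+z/L)|}\ll\frac1{1+|t+y/L|}\ll\frac{1+|y|}T.
\]
Thus $A_-(s)\ll1/(TL)$. By Proposition~\ref{prop:cutoff}, for almost every
$t\in J_0$,
\[
 |1-\zeta(s)M_N(s)|\ll\frac{Y^{\eps Y}}{(1+\Delta_1)^2}+\frac1L.
\]
Let $I\subset J_0$ be an interval of length $1/\cL$, and put $Y_I=\min_IY$. By
\eqref{eq:Y} and \eqref{eq:count}, we have $Y\le Y_I+2$ on $I$, and there are
$O(Y_I)$ ordinates within distance $1/\cL$ of $I$. Therefore
\[
 \int_I\frac{dt}{(1+\Delta_1)^2}
 \ll\frac{Y_I}L+\frac1{\theta^2\cL}\ll\frac{Y_I|I|}\theta,
\]
and consequently
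\[
 \int_I|1-\zeta(s)M_N(s)|^q\,dt\ll\frac1\theta\int_IY^{2q\eps Y}\,dt.
\]
Take $\eps=c_0/(2q)$, sum over consecutive intervals covering $[T,2T]$, and
apply Lemma~\ref{lem:tail}.
\end{proof}

\section{Nearly optimal mollifiers}\label{sec:optimal}

In this section we fix an admissible $w$ whose density is supported in
$[1/2,1]$. We also fix $\theta\ge40$ and let $T\to\infty$. All estimates hold
for $T\ge T_0(\theta)$. Implied constants are independent of $\theta$, except
in the proof of Proposition~\ref{prop:realization} and in error terms
$O(T^{-A})$, where $A$ is arbitrarily large. The conjecture \eqref{eq:pc} is
used only where it is mentioned.

\subsection{A sum over primes}
For $\theta-1\le b\le\theta+2$, put $g_b(\alpha)=w(\theta(\alpha-b))$ and
\[
 U_b(v)=-\frac1{\cL}\sum_{n\ge2}\frac{\Lambda(n)}{n^v}\,
 g_b\Bigl(\frac{\log n}{\cL}\Bigr).
\]
Thus $g_b(\alpha)=1$ for $\alpha\le b$, and $U_b$ has length at most
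$T^{b+1/\theta}$. We also put
\[
 G_b(z)=e^{bz}\,\widehat k(z/\theta),\qquad
 \kappa_b(z)=\int_0^\infty g_b(\alpha)e^{\alpha z}\,d\alpha
 =\frac{G_b(z)-1}z.
\]

\begin{lemma}\label{lem:explicit}
Let $v=s+a/\cL$, where $t\in J$ and $-\cL/4\le a\le\cL/4$. Then, uniformly,
\begin{align}
 U_b(v)&=\sum_{|u_\gamma|\le\cL^7}\kappa_b(iu_\gamma-a)-\frac12+o(1)
 \label{eq:explicit}\\
 &=\sum_{|u_\gamma|<1}\kappa_b(iu_\gamma-a)
 +O\bigl(e^{2\theta|a|}(Y(t)+\log\theta)\bigr).\label{eq:local}
\end{align}
\end{lemma}
\begin{proof}
By continuity in $a$, we may assume that $\zeta(v)\ne0$. Mellin inversion
gives
\[
 U_b(v)=\frac1{2\pi i\cL}\int_{\re z=2\cL}
 \frac{\zeta'}{\zeta}(v+z/\cL)\,G_b(z)\,\frac{dz}z.
\]
Move the contour to $\re(v+z/\cL)=-1$. By \eqref{eq:decay}, the new integral,
the pole of $\zeta$, and the zeros with $|u_\gamma|>\cL^7$ contribute $o(1)$.
Hence
\[
 U_b(v)=\frac1{\cL}\frac{\zeta'}{\zeta}(v)
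 +\sum_{|u_\gamma|\le\cL^7}\frac{G_b(iu_\gamma-a)}{iu_\gamma-a}+o(1),
\]
and Lemma~\ref{lem:partial} gives \eqref{eq:explicit}.

Next, $G_b(iu-a)\ll e^{2\theta|a|}(1+|u|/\theta)^{-1}$. Partial summation with
\eqref{eq:count}, over $1\le|u_\gamma|\le\cL^7$, gives
\[
 \sum\frac1{iu_\gamma-a}\ll Y(t),\qquad
 \sum\frac1{|u_\gamma|(1+|u_\gamma|/\theta)}\ll Y(t)+\log\theta.
\]
In the first sum, the main term is $O(1)$ because the range is symmetric. This
proves \eqref{eq:local}.
\end{proof}

We write $U_-$, $U_+$ and $U_0$ for the polynomials $U_b$ with
\[
 b=\theta+1-\frac2\theta,\qquad b=\theta+1+\frac1\theta,\qquad
 b=\theta-\frac2\theta,
\]
respectively. For the rest of the paper,
\[
 H=1-U_-/\theta.
\]
This polynomial has length at most $N_1=NT^{1-1/\theta}$, and its coefficients
are bounded by $2$. Since $|\kappa_b(iu-a)|\le2\theta e^{2\theta|a|}$, formula
\eqref{eq:local} gives
\begin{equation}\label{eq:Hbound}
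 H(s+a/\cL)\ll Y(t)e^{2\theta|a|},\qquad t\in J,\quad|a|\le\cL/4.
\end{equation}
It follows that \eqref{eq:H} holds for $t\in J_0$, with $C_0$ independent of
$\theta$. Indeed, for $|y|\le L\cL^2$ we use \eqref{eq:Hbound} at height
$t+y/L$, together with \eqref{eq:Y}. For larger $|y|$ we have
$|H|\le2N_1\le\exp(|y|^{1/2})$.

Let $d_\gamma$ be $L$ times the distance from $\gamma$ to the nearest other
ordinate, with $d_\gamma=0$ for a multiple zero. We have
$\kappa_b(0)=\theta+O(1)$ and $|\kappa_b(iu)|\le\min(2\theta,2/|u|)$.
Therefore \eqref{eq:local}, with $t=\gamma\in J$ and $a=0$, gives
\begin{equation}\label{eq:Hzero}
 H(\rho)\ll Y(\gamma)\Bigl(\frac{\log\theta}\theta+\frac1{1+d_\gamma}\Bigr).
\end{equation}

\begin{lemma}\label{lem:remainder}
Assume \eqref{eq:pc}. For every $\eps>0$,
\[
 \frac1T\int_{J_0}|E_H(s)|^2\,dt\ll_\eps\theta^{-3+\eps}.
\]
\end{lemma}
\begin{proof}
We have $d_{\gamma_1}\le2\Delta_2$, and $Y(\gamma_1)\ll Y(t)(1+\Delta_1)$ by
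\eqref{eq:Y}. Hence Proposition~\ref{prop:cutoff} and \eqref{eq:Hzero} give,
for every $\eta>0$,
\[
 |E_H(s)|^2\ll_\eta Y^{\eta Y}\Psi(t),\qquad
 \Psi(t)=\frac1{(1+\Delta_1)^2}
 \Bigl(\frac{\log^2\theta}{\theta^2}+\frac1{(1+d_{\gamma_1})^2}\Bigr).
\]
By \eqref{eq:pc}, for each fixed $r\ge1$ there are $O(T\cL r^3\theta^{-3})$
ordinates $\gamma\in J$ with $d_\gamma\le r$. Summing over the dyadic values
$1\le r\le2\theta$, we obtain
\[
 \sum_{\gamma\in J}(1+d_\gamma)^{-2}\ll T\cL\theta^{-2}.
\]
Consequently,
\[
 \frac1T\int_{J_0}\Psi(t)\,dt
 \ll\frac1{TL}\sum_{\gamma\in J}
 \Bigl(\frac{\log^2\theta}{\theta^2}+\frac1{(1+d_\gamma)^2}\Bigr)
 \ll\frac{\log^2\theta}{\theta^3}.
\]
Take $q>1$ and $\eta=c_0/q$. Since $\Psi\le2$, H\"older's inequality and
Lemma~\ref{lem:tail} bound the required mean square by
$O_q((\theta^{-3}\log^2\theta)^{1-1/q})$. Now choose $q$ large.
\end{proof}

\subsection{Realization by a Dirichlet polynomial}
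For the present choice of $H$, the integral $A_-$ cannot be discarded. We
convert it into a Dirichlet polynomial of length $N$.

\begin{proposition}\label{prop:realization}
There is a mollifier $M$ of length $N$, with $|a_n|\le1$, such that
\[
 1-\zeta(s)M(s)=\frac{U_-(s)}\theta+E_H(s)+o(1)
\]
uniformly for $t\in J_0$.
\end{proposition}
\begin{proof}
Consider the entire function
\[
 \Phi(v)=\frac1{\sqrt\pi}\int_{0.7T}^{2.5T}e^{(v-i\tau)^2}\,d\tau.
\]
It is bounded on each fixed vertical strip. There it equals $1+O(e^{-T})$ for
$0.8T\le\im v\le2.3T$, and it is $O(e^{-T-|\im v|})$ for $\im v\notin J$.

Put $\sigma_0=1/2-1/\theta$. We may insert $\Phi$ into the integral defining
$A_-$, since by \eqref{eq:decay} the range $|v-s|\ge T/10$ is negligible.
Thus, for $t\in J_0$,
\[
 A_-(s)=-\frac1{2\pi i}\int_{\re v=\sigma_0}
 \frac{\Phi(v)H(v)}{\zeta(v)}\,\frac{\widehat k(L(v-s))}{v-s}\,dv+O(T^{-2}).
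\]
For $x>0$, define
\begin{equation}\label{eq:phi}
 \varphi(x)=\Bigl(1-w\Bigl(\frac{\log x}L\Bigr)\Bigr)
 \frac1{2\pi i}\int_{\re v=\sigma_0}
 \frac{\Phi(v)H(v)}{\zeta(v)}\,x^{v-1}\,dv.
\end{equation}
This function vanishes for $x\le\sqrt N$. For $\re v<1/2$, integration by
parts gives
\[
 \int_0^\infty\Bigl(1-w\Bigl(\frac{\log x}L\Bigr)\Bigr)x^{v-s-1}\,dx
 =-\frac{\widehat k(L(v-s))}{v-s}.
\]
By Fubini's theorem,
\begin{equation}\label{eq:continuous}
 A_-(s)=\int_{\sqrt N}^\infty\varphi(x)x^{-s}\,dx+O(T^{-2}).
\end{equation}

We first show that the range $x\ge N$ is negligible. Move the contour in
\eqref{eq:phi} to $\re v=-m$, where $m\ge3$ is a fixed odd integer. On this
line $|H(v)|\le2N_1^{m+1}$, while the functional equation gives
$1/\zeta(v)\ll_m(1+|\im v|)^{-m-1/2}$. At the trivial zeros, $\Phi$ is
$O(e^{-T})$. Since $N_1=NT^{1-1/\theta}$, we obtain
\[
 \varphi(x)\ll_m T^{3/2-(m+1)/\theta}(N/x)^{m+1}+e^{-T/2}x^{-3},\qquad x\ge N.
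\]
For $m$ large in terms of $\theta$, this range contributes $O(T^{-2})$ to
\eqref{eq:continuous}.

On the line $\re v=\sigma_0$, for $\im v\in J$, we have $H(v)\ll T^3$ by
\eqref{eq:Hbound}, and $1/\zeta(v)\ll T$. Hence
\[
 \varphi(x)\ll T^5x^{-1/2},\qquad
 \frac d{dx}\bigl(\varphi(x)x^{-s}\bigr)\ll T^6x^{-2}.
\]
Euler's summation formula now gives
\[
 \sum_{n\le N}\varphi(n)n^{-s}-\int_{\sqrt N}^N\varphi(x)x^{-s}\,dx
 \ll T^6N^{-1/2}\ll T^{-2}.
\]
Therefore $M(s)=A_+(s)+\sum_{n\le N}\varphi(n)n^{-s}$ equals
$A_+(s)+A_-(s)+O(T^{-2})$. The asserted formula follows from the definition of
$E_H$ and the bound $\zeta(s)\ll T$.

Finally, $h(n)=\Lambda(n)/L$ for $2\le n\le N$, and $\mu*\Lambda=-\mu\log$.
By \eqref{eq:Aplus}, the coefficients of $M$ are
\[
 a_n=\mu(n)\Bigl(1-\frac{\log n}L\Bigr)w\Bigl(\frac{\log n}L\Bigr)+\varphi(n).
\]
The second term vanishes for $n\le\sqrt N$. For $n>\sqrt N$ it is
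$O(T^{-5})$, and the first term has modulus at most $1/2$. Thus $a_1=1$ and
$|a_n|\le1$.
\end{proof}

\subsection{Mean values}
Fix a smooth function $0\le\psi\le1$ supported in $[0.9,2.1]$. For functions
on the critical line, put
\[
 \ip fg=\frac1T\int_{\R}f(s)\overline{g(s)}\,\psi(t/T)\,dt,\qquad
 \omega=\int_{\R}\psi(r)\,dr,
\]
and let $\norm\cdot$ be the corresponding seminorm. Repeated integration by
parts gives
\begin{equation}\label{eq:orthogonal}
 \ip{m^{-s}}{n^{-s}}=O(T^{-A}),\qquad m/n\notin(1/2,2).
\end{equation}
For $t\in J$ and $T^{1+1/(2\theta)}\le X\le2N$, we also have
\begin{equation}\label{eq:zeta-sum}
 \zeta(s)=\sum_{n\ge1}w(n/X)n^{-s}+O(T^{-A}).
\end{equation}
To see this, write the sum as a Mellin integral and move the contour a fixed
distance $m$ to the left. The new integral is $O_m((T/X)^m)$. The pole of
$\zeta$ is negligible, because the Mellin transform of $w$ decays rapidly.

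The function
\[
 K_b(u)=2\re\kappa_b(iu)=\int_{\R}g_b(|\alpha|)e^{i\alpha u}\,d\alpha
\]
is even and belongs to the Schwartz class. By \eqref{eq:explicit},
\begin{equation}\label{eq:real-part}
 2\re U_b(s)=\Sigma_b-1+o(1),\qquad
 \Sigma_b=\sum_\gamma K_b(\cL(\gamma-t)).
\end{equation}

The next lemma shows that the inner product of $1-\zeta M$ with $U_+$ does not
depend on the mollifier.

\begin{lemma}\label{lem:projection}
Let $M$ be a mollifier of length $N$ with coefficients $T^{O(1)}$, and put
$R=1-\zeta M$. Then
\[
 \ip R{U_+}=\omega+o(1+\norm R).
\]
\end{lemma}
\begin{proof}
Let $b=\theta+1+1/\theta$. By \eqref{eq:zeta-sum}, we have
$R=R_1+O(T^{-A})$ on $J$, where $R_1$ is a Dirichlet polynomial supported on
$2\le n\le T^{b-1/(2\theta)}$. By \eqref{eq:orthogonal}, both $\ip{R_1}1$ and
$\ip{R_1}{\overline{U_+}}=\ip{R_1U_+}1$ tend to zero. Hence
\eqref{eq:real-part} gives
\[
 \ip R{U_+}=\ip{R_1}{\Sigma_b}+o(1+\norm R).
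\]
Put $f(t)=R_1(s)\psi(t/T)$ and $K(t)=\cL K_b(\cL t)/(2\pi)$, so that
\[
 \ip{R_1}{\Sigma_b}=\frac{2\pi}{T\cL}\sum_\gamma(f*K)(\gamma).
\]
The Fourier transform of $K$ is $g_b(|\xi|/\cL)$. It equals $1$ within
distance $1$ of every frequency of $R_1$. Thus the Fourier transform of
$f-f*K$ and its second derivative have $L^1$-norm $O(T^{-A})$, and
\[
 (f*K)(\gamma)=f(\gamma)+O\bigl(T^{-A}(1+\gamma^2)^{-1}\bigr).
\]
Since $R(\rho)=1$, we have $f(\gamma)=(1+O(T^{-A}))\psi(\gamma/T)$. The zero
counting formula completes the proof.
\end{proof}

\begin{lemma}\label{lem:variance}
Assume \eqref{eq:pc}. For $b,b'\in[\theta-1,\theta+2]$,
\[
 \re\ip{U_b}{U_{b'}}\longrightarrow
 \omega\int_0^\infty g_b(\alpha)g_{b'}(\alpha)\min(\alpha,1)\,d\alpha.
\]
\end{lemma}
\begin{proof}
For every even Schwartz function $f$, the conjecture \eqref{eq:pc} implies
\begin{multline}\label{eq:pc-smooth}
 \frac{2\pi}{T\cL}\sum_{\gamma,\gamma'}\psi\Bigl(\frac\gamma T\Bigr)
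 f\Bigl(\frac{\cL(\gamma-\gamma')}{2\pi}\Bigr)\\
 \longrightarrow\omega f(0)+\omega\int_{\R}f(x)
 \Bigl(1-\frac{\sin^2\pi x}{(\pi x)^2}\Bigr)dx.
\end{multline}
Indeed, for step functions $\psi$ and $f$ of compact support, this follows by
applying \eqref{eq:pc} at fixed multiples of $T$ and subtracting. The general
case follows by approximation. The tails are controlled because, by
\eqref{eq:pc} and the Cauchy--Schwarz inequality, only $O(T\cL)$ pairs in
$J\times J$ have their normalized difference in any given unit interval.

Put $g(\alpha)=g_b(|\alpha|)g_{b'}(|\alpha|)$ and
$f(x)=\int_{\R}g(\alpha)e^{2\pi i\alpha x}\,d\alpha$. Then
$(K_b*K_{b'})(2\pi x)=2\pi f(x)$. Expand $\ip{\Sigma_b}{\Sigma_{b'}}$ and
replace $\psi(t/T)$ by $\psi(\gamma/T)$, at a cost $o(1)$. The result is the
left side of \eqref{eq:pc-smooth}. By Parseval's identity and $g(0)=1$,
\[
 \ip{\Sigma_b}{\Sigma_{b'}}\longrightarrow
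 \omega+\omega\int_{\R}g(\alpha)\min(|\alpha|,1)\,d\alpha.
\]
On the other hand, \eqref{eq:real-part} and \eqref{eq:orthogonal} give
\[
 \ip{\Sigma_b}{\Sigma_{b'}}=\omega+2\re\ip{U_b}{U_{b'}}+o(1).
 \qedhere
\]
\end{proof}

\subsection{The minimum and Levinson's mollifier}
Assume \eqref{eq:pc}. Lemma~\ref{lem:variance} gives
\begin{equation}\label{eq:norms}
 \begin{aligned}
 \norm{U_+}^2&=\omega\bigl(\theta+\tfrac12+O(\theta^{-1})\bigr),&
 \norm{U_+-U_-}^2&\ll\theta^{-1},\\
 \norm{U_0}^2&=\omega\bigl(\theta-\tfrac12+O(\theta^{-1})\bigr),\quad&
 \re\ip{U_+}{U_0}&=\omega\bigl(\theta-\tfrac12+O(\theta^{-1})\bigr).
 \end{aligned}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}]
For the lower bound, choose $\psi$ supported in $[1,2]$ with
$\omega\ge1-\theta^{-2}$. Let $M$ be a mollifier as in
Lemma~\ref{lem:projection}. We may assume that $\I(M)\le1$, so that
$\norm R\le1$. By that lemma and \eqref{eq:norms},
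\[
 \I(M)\ge\norm R^2\ge\frac{|\ip R{U_+}|^2}{\norm{U_+}^2}
 =\frac1{\theta+1/2}+O(\theta^{-3}).
\]

For the upper bound, choose $\psi=1$ on $[1,2]$ with
$\omega\le1+\theta^{-2}$. Let $M$ be the mollifier of
Proposition~\ref{prop:realization}, and put $R=1-\zeta M$. By
Lemma~\ref{lem:remainder} and \eqref{eq:norms},
\[
 \norm{R-U_+/\theta}^2
 \ll\theta^{-2}\norm{U_+-U_-}^2+\norm{E_H}^2+o(1)
 \ll_\eps\theta^{-3+\eps}.
\]
In particular, $\norm R$ is bounded. Decompose $R$ into its projection on
$U_+$ and an orthogonal part. The latter has norm at most
$\norm{R-U_+/\theta}$. Lemma~\ref{lem:projection} therefore gives
\[
 \I(M)\le\norm R^2
 \le\frac{|\ip R{U_+}|^2}{\norm{U_+}^2}+\norm{R-U_+/\theta}^2
 =\frac1{\theta+1/2}+O_\eps(\theta^{-3+\eps}).
 \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:levinson}]
Choose $\psi$ supported in $[1,2]$ with $\omega\ge1-\theta^{-2}$, and put
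$R=1-\zeta V_N$. We may again assume that $\norm R\le1$. For $2\le n\le N$,
\[
 \sum_{d\mid n}\mu(d)\Bigl(1-\frac{\log d}L\Bigr)=\frac{\Lambda(n)}L.
\]
By \eqref{eq:zeta-sum} with $X=2N$, the function $R-U_+/\theta$ therefore
agrees, up to $O(T^{-A})$, with a Dirichlet polynomial supported on $n>N$. The
length of $U_0$ is at most $NT^{-1/\theta}$. Hence \eqref{eq:orthogonal} and
\eqref{eq:norms} give
\[
 \re\ip R{U_0}=\frac1\theta\re\ip{U_+}{U_0}+o(1)
 =\omega\Bigl(1-\frac1{2\theta}+O(\theta^{-2})\Bigr).
\]
Together with Lemma~\ref{lem:projection} and \eqref{eq:norms}, this yields
\begin{align*}
 \re\ip R{U_++U_0}&=\omega\Bigl(\frac{4\theta-1}{2\theta}
 +O(\theta^{-2})\Bigr),\\
 \norm{U_++U_0}^2&=\omega\bigl(4\theta-1+O(\theta^{-1})\bigr).
\end{align*}
By the Cauchy--Schwarz inequality,
\[
 \I(V_N)\ge\norm R^2\ge\frac1\theta-\frac1{4\theta^2}+O(\theta^{-3}).
\]
Theorem~\ref{thm:optimal}, with $\eps=1/2$, gives
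\[
 \I_*(\theta,T)=\frac1\theta-\frac1{2\theta^2}+O(\theta^{-5/2})
\]
for large $T$. The difference exceeds $1/(5\theta^2)$ when $\theta$ is
sufficiently large.
\end{proof}

\end{document}
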